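\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}

\title{Asymptotic enumeration of Skolem and Langford pairings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An asymptotic formula is proved for the number of ways to split $\{1,\dots,2n\}$ into pairs with differences $h+1,\dots,h+n$, for every fixed $h$. The cases $h=0$ and $h=1$ are the counting problems of Skolem and Langford. Unless parity forces it to vanish, this number is $(C_h+o(1))\,n!\,\rho^n$, where $\rho$ comes from an entropy problem for measures with uniform marginals and $C_h$ from a Fredholm determinant. The rate $\rho$ is shown to be smaller than the heuristic value $4/e^2$, and the limit shape of a random pairing is identified. Cyclic Steiner triple systems of order $6n+1$ are counted by the same method.
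\end{abstract}

\maketitle

\section{Introduction}

Pairings of an interval with prescribed differences have been studied since the 1950s. In 1957 Skolem \cite{Sk} showed that $\{1,\dots,2n\}$ can be split into pairs with differences $1,\dots,n$ exactly when $n\equiv 0,1 \pmod 4$. In 1958 Langford \cite{La} asked the same question for the differences $2,\dots,n+1$, and Davies \cite{Da} found the condition $n\equiv 0,3\pmod 4$. Existence for an arbitrary run of consecutive differences was settled by Simpson \cite{Sp}. The number of solutions has been computed for small $n$, but its order of growth has remained open.

This paper determines that number up to a factor $1+o(1)$. The starting point is the work of Mukherjee \cite{Mu} on exponential families on permutations. There a permutation is replaced by a measure with uniform marginals, as in \cite{HKMRS}, and a sum over permutations is evaluated by maximizing entropy. The maximizer is found by rescaling a kernel with one factor for each marginal (see also \cite{Cs,Sink}). A pairing is an involution $\pi$, and prescribing its differences amounts to making one more marginal uniform, that of $|\pi(i)-i|$. The difficulty is that this marginal has to be exactly uniform, which is an event that weak convergence does not detect.

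\subsection{Langford's coloured blocks}

Langford's question came from a child's pile of blocks, two of each colour, in the order
$$3\ \ 1\ \ 2\ \ 1\ \ 3\ \ 2.$$
Here $k$ blocks lie between the two blocks of colour $k$, so the positions are split into pairs with differences $2,3,4$.

For a fixed integer $h\ge 0$, let $L_h(n)$ be the number of partitions of $\{1,\dots,2n\}$ into $n$ pairs with differences $h+1,\dots,h+n$. Such a partition is called a \emph{pairing}, and mirror images are counted separately. Every pairing has as many pairs of two even numbers as pairs of two odd numbers. Hence $L_h(n)=0$ unless the number $n_0$ of even integers among $h+1,\dots,h+n$ is even, in which case $n$ is called \emph{admissible}.

\subsection{Some earlier results}

Abrham \cite{Ab} proved an exponential lower bound for the number of Skolem pairings, and better exponential bounds for related sequences were obtained by Donovan and Grannell \cite{DG}. The exact values of $L_0(n)$ and $L_1(n)$ for $n<30$ are given by Assarpour, Bar-Noy and Liu \cite{ABL}. Knuth \cite[opening of Chapter 7]{Kn} gives a probabilistic heuristic which suggests that $L_1(n)$ is roughly of order $(4n/e^3)^{n+1/2}$, that is, of order $n!\,(4/e^2)^n$.

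The closest rigorous results concern other problems. Simkin \cite{Si} used limit objects and entropy maximization to count $n$-queens configurations up to a factor $e^{o(n)}$. Kwan, Safavi and Wang \cite{KSW} count perfect matchings in dense hypergraphs with the same accuracy. Eberhard, Manners and Mrazovi\'c obtain the accuracy $1+o(1)$ for transversals of the addition table of $\Z_n$ with $n$ odd \cite{EMM}, and of quasirandom Latin squares \cite{EMM2}. In their setting the entropy maximizer is uniform, which is not the case for pairings.

\subsection{Statement of main results}

\begin{defn}
Let $\Omega:=\{(x,y):0\le x\le y\le 2,\ y-x\le 1\}$. Let $\cM$ be the set of measurable $g\ge 0$ which vanish outside $\Omega$ and satisfy
$$\int [g(x,y)+g(y,x)]\,dy=1\ \text{ for a.e. }x\in[0,2],\qquad \int g(x,x+s)\,dx=1\ \text{ for a.e. }s\in[0,1].$$
For bounded $g\in\cM$ let $\mathcal K_g$ be the symmetric operator on $L^2[0,2]\oplus L^2[0,1]$ with kernel
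$$\mathcal K_g(x,y)=g(x,y)+g(y,x),\quad \mathcal K_g(x,s)=g(x,x+s)+g(x-s,x),\quad \mathcal K_g(s,s')=0,$$
where $x,y$ belong to the first interval and $s,s'$ to the second. Let $\mathcal P$ be the orthogonal projection on the function equal to $1$ on the first interval and to $-2$ on the second.
\end{defn}

For a symmetric Hilbert--Schmidt operator $T$ with eigenvalues $\lambda_i$, write $\det_2(I+T)=\prod_i(1+\lambda_i)e^{-\lambda_i}$.

\begin{thm}\label{main}
Fix $h\ge0$, and let $n\to\infty$ through admissible values.
\begin{enumerate}[(a)]
\item The minimum $H:=\min_{g\in\cM}\int_\Omega g\log g$ is attained at a unique $g$. On $\Omega$ it has the form
$$g(x,y)=e^{a(x)+a(y)+b(y-x)},$$
with $a$ and $b$ Lipschitz.
\item With $\rho:=e^{-1-H}$ one has
$$L_h(n)=(C_h+o(1))\,n!\,\rho^n,$$
where
$$C_h:=\frac{2\sqrt6\,\exp\big\{(h+\frac12)(b(0)-b(1))-\frac12-\frac12\int_\Omega g^2\big\}}{\det_2(I+\mathcal K_g+\mathcal P)^{1/2}}\in(0,\infty).$$
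\item The rate satisfies $e^{-2/3}<\rho<4/e^2$.
\item For a uniformly random pairing, the measure which puts mass $1/n$ at $(i/n,j/n)$ for each pair $i<j$ converges weakly in probability to $g(x,y)\,dx\,dy$.
\end{enumerate}
\end{thm}

\begin{remark}
By parts (b) and (c), the heuristic $n!\,(4/e^2)^n$ has the right form but is too large by an exponential factor. No closed form is claimed for $\rho$ or $C_h$.
\end{remark}

The theorem is deduced from a version for finite $n$ which comes with an error rate.

\begin{defn}\label{def:E}
Let $V$ be the disjoint union of the \emph{positions} $\{1,\dots,2n\}$ and the \emph{differences} $\{h+1,\dots,h+n\}$. Let $E$ consist of the triples $\{i,j,d\}$ of two positions and a difference with $j-i=d$. Thus a pairing is a partition of $V$ into members of $E$. For a function $\phi$ on $V$ and $f\subset V$ put $\phi(f):=\sum_{v\in f}\phi_v$. Let $\Pi$ be the orthogonal projection in $\R^V$ on the vector equal to $1$ at positions and to $-2$ at differences.
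\end{defn}

\begin{thm}\label{finite}
Fix $h\ge 0$, and let $n$ be large and admissible.
\begin{enumerate}[(a)]
\item There is $\phi\in\R^V$, vanishing at position $1$, such that the weights $p_f:=n^{-1}e^{\phi(f)}$, $f\in E$, satisfy $\sum_{f\ni v}p_f=1$ for all $v$. One has $\phi=O(1)$, and $\phi$ changes by $O(1/n)$ between consecutive positions and between consecutive differences.
\item Let $\Gamma_{uv}:=\sum_{f\ni u,v}p_f$ for $u,v\in V$. Then
$$L_h(n)=\Big(1+O\Big(\frac1n\Big)\Big)\,4\sqrt{3\pi n}\,\Big(\frac n{e^2}\Big)^n\,\frac{\exp\{-\phi(V)-\frac12\sum_fp_f^2\}}{\det(\Gamma+\Pi)^{1/2}}.$$
\item For fixed $k$ and disjoint $f_1,\dots,f_k\in E$, a uniformly random pairing contains all of them with probability $(1+O(1/n))\,p_{f_1}\cdots p_{f_k}$, uniformly in the triples.
\end{enumerate}
\end{thm}

Skolem's pairings are a classical source of cyclic Steiner triple systems. The next proposition counts all such systems of order $6n+1$.

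\begin{ppn}\label{sts}
For $q=6n+1$, the number of Steiner triple systems on $\Z_q$ which are invariant under translation is
$$\big(\sqrt3+O(1/q)\big)\,(q/e^2)^{(q-1)/6}.$$
\end{ppn}

\subsection{Main contributions}

This paper gives the asymptotic number of Skolem and Langford pairings, the local and global statistics of a random pairing, and the asymptotic number of cyclic Steiner triple systems of order $6n+1$. The main tool is Theorem \ref{tool}, which compares the normalizing constants of two weighted triple systems with uniform marginals. Its key step is Lemma \ref{high}: as a function of the set of deleted vertices, the normalizing constant has exponentially small differences of order $\kappa n$. A recursion then carries this information down to differences of bounded order.

Several ingredients come from earlier work. The variational problem and its solution by rescaling follow \cite{Mu}. Lemma \ref{entropy} is a weighted form of the entropy bound of Radhakrishnan \cite{Ra} and Linial and Luria \cite{LL}. A determinant like the one above appears in McCullagh's approximation of permanents \cite{Mc}, and the factor $\exp(-\frac12\sum p_f^2)$ corresponds to the constant $e^{-1/2}$ of \cite{EMM}. Splitting off large Fourier coefficients is standard, and was used for large deviations by Chatterjee and Dembo \cite{CD}. Sharpening a crude bound through a hierarchy of equations is familiar from random matrix theory \cite{BG}, and checking a guessed formula against a recursion is the strategy of Liebenau and Wormald \cite{LW}.

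\subsection{Outline}

Section \ref{sec:eg} translates cyclic Steiner triple systems into partitions into triples. Section \ref{sec:data} compares Theorem \ref{main} with the known exact counts. Appendix \ref{app1} states Theorem \ref{tool} and derives the main results from it. Appendix \ref{app2} proves Theorem \ref{tool}.

\section{An example: cyclic Steiner triple systems}\label{sec:eg}

Let $q=6n+1$, and identify the nonzero elements of $\Z_q$ up to sign with $\{1,\dots,3n\}$. Three distinct elements form a \emph{difference triple} if they have representatives with $u+v+t=0$. Since $q$ is odd, these representatives are unique up to a common sign. Such a triple is the set of differences of exactly two translation orbits of triples in $\Z_q$, namely those of $\{0,u,u+v\}$ and $\{0,v,u+v\}$. All orbits have size $q$, because $3\nmid q$. A union of orbits is therefore a Steiner triple system exactly when its sets of differences are difference triples which partition $\{1,\dots,3n\}$. So the number in Proposition \ref{sts} is $2^n$ times the number of these partitions.

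Given $u$, the element $v$ must avoid the five distinct values $0,\pm u,-2u,-u/2$, and so $u$ lies in $(q-5)/2=3n-2$ difference triples. Constant weights thus have uniform marginals and no rescaling is needed. This is why the answer is explicit here.

\section{Analysis of the exact counts}\label{sec:data}

Theorem \ref{main} implies that $L_h(n)/(nL_h(n-1))\to\rho$ when both $n-1$ and $n$ are admissible, and that $0.5134<\rho<0.5414$. The counts in \cite{ABL} give the following values.
\begin{center}
\begin{tabular}{c|ccc}
$(h,n)$&$(0,25)$&$(0,29)$&$(1,28)$\\ \hline
$L_h(n)/(nL_h(n-1))$&$0.51462$&$0.51463$&$0.51401$
\end{tabular}
\end{center}
The theorem also shows that along multiples of $4$
$$\frac{L_1(n)}{L_0(n)}\to e^{b(0)-b(1)}=\frac{\int_0^1e^{a(x)+a(x+1)}dx}{\int_0^2e^{2a(x)}dx}\le\frac12 .$$
At $n=28$ this ratio is $0.455$. These figures are not used in the proofs.

\section{Appendix: Proofs of main results}\label{app1}

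Throughout, $n$ is large, and $c,C$ are positive constants which may change from line to line.

\subsection{Weighted triple systems}

Let $V$ be a set of $3n$ vertices which is the disjoint union of one or two intervals of integers, each of length at least $n$. The intervals are cut into subintervals with lengths between $n^{0.9}$ and $2n^{0.9}$, called \emph{blocks}. Separately, $V$ is divided into a fixed number of \emph{classes} of size at least $cn$, and $u\sim v$ means that $u,v$ are in the same class.

The \emph{type} of a triple is the vector which counts its vertices in each class. Fix a linearly independent set of types in which every class occurs, and call triples of these types \emph{allowed}. Let $\cN$ be the space of real functions $\phi$ which are constant on classes and have $\phi(f)=0$ for all allowed $f$. The orthogonal projection $\Pi$ on $\cN$ has entries $O(1/n)$.

Consider weights $w_f\ge0$ on triples, vanishing unless $f$ is allowed. They are \emph{stochastic} if $\sum_{f\ni v}w_f=1$ for every $v$. In that case put
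$$\Gamma:=\sum_fw_f1_f1_f^{\mathsf T},\qquad K:=\Gamma-I .$$
The matrix $K$ has zero diagonal, and its entries add up to $6n$. For $\xi\in\C^V$ let $M(\xi)$ be the matrix with entries $\sum_tw_{\{u,v,t\}}\xi_t$, where sets with fewer than three elements have weight $0$. For $W\subset V$ let $Z_w(W)$ be the sum of $\prod_fw_f$ over all partitions of $W$ into triples $f$.

\begin{defn}
Weights with $\sum_{f\ni v}w_f\le C$ for all $v$ are \emph{rigid} if each allowed type has total weight at least $cn$, and
\begin{equation}\label{rigid}
\sum_{u\sim v}|\phi_u-\phi_v|^\theta\le Cn\sum_fw_f|\phi(f)|^\theta
\end{equation}
for $\theta\in\{1,2\}$ and every function $\phi$ from $V$ to $\R$ or to $\R/2\pi\Z$. Here $|\cdot|$ is the distance to $0$.
\end{defn}

\begin{lem}\label{gap}
Let $w$ be rigid, and let $\phi,\theta$ be as above.
\begin{enumerate}[(a)]
\item There is a function $\bar\phi$, constant on classes, with
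$$\sum_v|\phi_v-\bar\phi_v|^\theta+n\max_{f\text{ allowed}}|\bar\phi(f)|^\theta\le C\sum_fw_f|\phi(f)|^\theta.$$
\item If $\phi$ is real, some $\phi'\in\phi+\cN$ has $\sum_v|\phi'_v|^\theta\le C\sum_fw_f|\phi(f)|^\theta$.
\item Suppose also that $w$ is stochastic and $K_{uv}=O(1/n)$. Then $\Gamma+\Pi\ge cI$, the matrix $R:=I-(\Gamma+\Pi)^{-1}$ has entries $O(1/n)$, and $\log\det(\Gamma+\Pi)=O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
In each class choose $u$ to minimize $\sum_{v\sim u}|\phi_u-\phi_v|^\theta$, and let $\bar\phi=\phi_u$ on that class. Then \eqref{rigid} bounds the first term in (a). By the triangle inequality $\sum_fw_f|\bar\phi(f)|^\theta$ obeys the same bound. This controls the second term, since $\bar\phi(f)$ depends only on the type of $f$. Part (b) follows because, by linear algebra in a fixed dimension, $\bar\phi$ is within $C\max_f|\bar\phi(f)|$ of $\cN$ in the supremum norm.

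Since $\phi^{\mathsf T}\Gamma\phi=\sum_fw_f\phi(f)^2$, the matrix $\Gamma$ vanishes on $\cN$ and is at least $c$ on $\cN^\perp$. The matrix $K':=K+\Pi$ has entries $O(1/n)$, so its rows have Euclidean norm $O(n^{-1/2})$. Hence $R=K'-K'(I+K')^{-1}K'$ has entries $O(1/n)$. Finally $K'$ has bounded trace, bounded Hilbert--Schmidt norm, and eigenvalues at least $c-1$. This bounds the logarithm of the determinant.
\end{proof}

\subsection{The comparison theorem}

\begin{defn}
Weights are \emph{regular} if they are stochastic, rigid, and satisfy the following conditions, in which $B,B'$ range over blocks.
\begin{enumerate}
\item[(R1)] For $u\ne v$ one has $K_{uv}\le C/n$ and $\sum_Lw_{L\cup\{u\}}w_{L\cup\{v\}}\le C/n^2$, the sum being over pairs $L$.
\item[(R2)] $\sum_{B,B'}|B||B'|\max_{u\in B,v\in B'}K_{uv}\le 6n+o(n)$.
\item[(R3)] For every $\xi\in\C^V$,
$$\|M(\xi)\|_{\op}\le\frac Cn\sum_B\sup_{\omega\in\R}\Big|\sum_{v\in B}\xi_ve^{\mathrm i\omega v}\Big|+Cn^{-0.6}\|\xi\|_2 .$$
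\end{enumerate}
\end{defn}

\begin{thm}\label{tool}
Suppose that the weights $tp+(1-t)r$ are regular, uniformly in $t\in[0,1]$, and that $Z_r(V)\ge e^{-2n}$. Put
$$\Phi(w):=Z_w(V)\,\det(\Gamma+\Pi)^{1/2}\exp\Big\{\frac12\sum_fw_f^2\Big\}.$$
\begin{enumerate}[(a)]
\item One has $\Phi(p)=(1+O(1/n))\Phi(r)$.
\item If $S$ is a union of a fixed number of disjoint allowed triples, then $Z_p(V\setminus S)=(1+O(1/n))Z_p(V)$.
\end{enumerate}
\end{thm}

\begin{remark}\label{check}
Three observations shorten the verification of the hypotheses.
\begin{enumerate}[(i)]
\item In \eqref{rigid} one may omit a bounded number of exceptional partners of each vertex. Indeed, for an exceptional pair one averages $|\phi_u-\phi_v|^\theta\le2|\phi_u-\phi_t|^\theta+2|\phi_t-\phi_v|^\theta$ over the $t\sim u$ which are exceptional for neither.
\item Suppose each class is one of the intervals of $V$, or its even or odd part. Let $r$ be constant on each allowed type and of order $n^{-2}$. Then $r$ is rigid, as one sees by averaging $\phi_u-\phi_v=\phi(L\cup\{u\})-\phi(L\cup\{v\})$ over the at least $cn^2$ pairs $L$ which make both triples allowed. It also satisfies (R3). Up to $O(n^{-2}\|\xi\|_2)$, each entry of $M(\xi)$ is a combination of the class sums of $\xi$ with coefficients $O(n^{-2})$, and these sums are controlled by $\omega=0,\pi$.
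\item If $p,r$ are regular and $r_f=O(n^{-2})$, then $tp+(1-t)r$ is regular uniformly in $t$. It is rigid because it dominates $p/2$ or $r/2$. In the second part of (R1), the terms involving $r$ add up to $O(n^{-2})$. The remaining conditions are convex.
\end{enumerate}
\end{remark}

For pairings, take $V$ and $E$ from Definition \ref{def:E}. The four classes are the even and odd positions and the even and odd differences. A triple is allowed if it consists of two positions and a difference with even sum. The three allowed types are linearly independent, and $\Pi$ is the projection of Definition \ref{def:E}.

\begin{lem}\label{Erigid}
Weights of order $1/n$ on $E$ are rigid.
\end{lem}

\begin{proof}
Each allowed type contains at least $cn^2$ members of $E$. Put $\Sigma:=\sum_{f\in E}|\phi(f)|^\theta$. Two positions of equal parity can be written as $i$ and $i+2d$ with $d<n$. If $d>h$ then
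$$\phi_i-\phi_{i+2d}=\phi(\{i,i+d,d\})-\phi(\{i+d,i+2d,d\}),$$
and each triple appears in at most two of these identities. By Remark \ref{check}(i), the positions contribute $O(\Sigma)$ to the left side of \eqref{rigid}. For differences $d\sim d'$ and a position $i\le n/2$,
$$\phi_d-\phi_{d'}=\phi(\{i,i+d,d\})-\phi(\{i,i+d',d'\})-(\phi_{i+d}-\phi_{i+d'}),$$
and $i+d\sim i+d'$. Averaging over $i$ and summing over $d,d'$ again gives $O(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
(a) The required $\phi$ is a critical point of the convex function
$$\Lambda(\phi):=\frac1n\sum_{f\in E}e^{\phi(f)}-\phi(V),$$
which is invariant under adding elements of $\cN$. To control it, a positive element of $\cM$ is constructed first. Let
\begin{equation}\label{G0}
G_0(x,y):=\tfrac12\big(|x-1|+|y-1|+|x-y|\big).
\end{equation}
Its restriction to $\Omega$ lies in $\cM$. Indeed, with $t=|x-1|$ the first marginal is $\frac{1+t^2}2+\frac{1-t^2}2$, and the second is $s^2+2\cdot\frac{1-s^2}2$.

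Let $T:=\Omega\cap[0.9,1.1]^2$ and $G_1:=(1-\tau_1)(1-\tau_2)(1-\tau_3)1_T$, where $\tau_1,\tau_2,\tau_3$ translate by $(-\frac14,0)$, $(0,\frac14)$, $(\frac14,\frac14)$. Then $G_1$ is supported in $\Omega$, equals $1$ on $T$, and satisfies $|G_1|\le8$. It integrates to $0$ along every line in any of the three directions. As $G_0\ge0.1$ outside $[0.9,1.1]^2$, the function $G:=G_0+G_1/100$ is at least $1/100$ for $x\le y$, and it has the same marginals as $G_0$.

For $f=\{i,j,d\}\in E$ with $i<j$ put $G_f:=G(i/n,j/n)$. Since $G$ has uniformly bounded variation along line segments in $[0,2]^2$, one has $n^{-1}\sum_{f\ni v}G_f=1+O(1/n)$ for all $v$. Let $N(\phi):=n^{-1}\sum_{f\in E}|\phi(f)|$. By Lemmas \ref{gap}(b) and \ref{Erigid} one may assume $\|\phi\|_1\le CN(\phi)$, and then
$$\Lambda(\phi)=\frac1n\sum_{f\in E}\big(e^{\phi(f)}-G_f\phi(f)\big)+O(\|\phi\|_1/n)\ge cN(\phi)-Cn .$$
As $\Lambda(0)=O(n)$, there is a minimizer with $\|\phi\|_1=O(n)$. It satisfies
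\begin{equation}\label{scale}
e^{-\phi_v}=\frac1n\sum_{f\in E,\ f\ni v}e^{\phi(f\setminus v)} .
\end{equation}
This sum has between $n/2$ and $2n$ terms, and each vertex occurs in at most two of the sets $f\setminus v$. Jensen's inequality gives $\phi\le C$, and then \eqref{scale} gives $\phi\ge-C$. Adding a bounded element of $\cN$ makes $\phi$ vanish at position $1$.

For the increments, put $\psi_i:=\phi_{i+1}-\phi_i$ for positions $i<2n$, and $\psi:=0$ at all other vertices. Shifting both positions of $f$ by one multiplies $p_f$ by $e^{\psi(f)}$. Comparing the marginals at $i$ and $i+1$ gives $\sum_{f\ni i}p_f(e^{\psi(f)}-1)=O(1/n)$ for $i<2n$. Since $\psi$ is bounded, this says that
\begin{equation}\label{shift}
\sum_{f\ni i}p'_f\,\psi(f)=O(1/n)\qquad(i<2n)
\end{equation}
for some weights $p'_f$ of order $1/n$ on $E$. Multiplying by $\psi_i$ and summing gives $\sum_fp'_f\psi(f)^2=O(n^{-1/2}\|\psi\|_2)$. The left side is at least $c\|\psi\|_2^2$ by Lemma \ref{gap}(b), because $\psi$ vanishes on the differences. So $\|\psi\|_2=O(n^{-1/2})$ and $\|\psi\|_1=O(1)$, and \eqref{shift} yields $\psi_i=O(1/n)$. The bound for consecutive differences now follows from \eqref{scale}.

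\medskip
(b) The weights $p$ are stochastic and rigid, with $K_{uv}=O(1/n)$. If $u\ne v$ and both $L\cup\{u\}$ and $L\cup\{v\}$ lie in $E$, then $L=\{i,d\}$ and $\{u,v\}=\{i-d,i+d\}$. This determines $L$, and (R1) follows.

By part (a), $nK_{uv}$ varies by $O(n^{-0.1})$ on $B\times B'$, unless $B\times B'$ is within bounded distance of one of the lines $i=j$, $|i-j|=n$, $i=d$, $i+d=2n$. This excludes a fraction $O(n^{-0.1})$ of the pairs of blocks, so (R2) holds.

For (R3) put $\xi'_v:=e^{\phi_v}\xi_v$, extended by zero outside each of the two intervals. The nonzero entries of $M(\xi)$ are
$$M(\xi)_{ij}=\tfrac1ne^{\phi_i+\phi_j}\xi'_{|i-j|},\qquad M(\xi)_{id}=M(\xi)_{di}=\tfrac1ne^{\phi_i+\phi_d}(\xi'_{i+d}+\xi'_{i-d}).$$
A Toeplitz or Hankel matrix built from a sequence has norm at most the supremum of the Fourier transform of that sequence. Replacing $e^{\phi}$ by a constant on each block changes the transform of $\xi'$ by $O(n^{-0.1}\|\xi\|_1)=O(n^{0.4}\|\xi\|_2)$. This proves (R3).

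For an allowed triple $f$ with difference $d$, let $r_f:=1/(n(n-1))$ if $d$ is even and $r_f:=1/n^2$ if $d$ is odd. These weights are stochastic, with $K_{id}=1/n$ and $K_{ij}=1/(2n)+O(n^{-2})$ for $i\ne j$. Together with Remark \ref{check}(ii), this shows that $r$ is regular. In a partition of $V$ into allowed triples, exactly half of the $n_0$ even differences receive two even positions. As $n_0=n/2+O(1)$, this gives
$$Z_r(V)=\binom{n_0}{n_0/2}\frac{n!^2}{2^{n_0}}\cdot\frac{(1-1/n)^{-n_0}}{n^{2n}}=(1+O(1/n))\,4\sqrt{\pi n}\,e^{1/2-2n}.$$

On vectors with zero sum on each class, the matrix $\Gamma+\Pi$ of $r$ has eigenvalue $1-n_0/(n(n-1))$ with multiplicity $2n-2$, and eigenvalue $1$ otherwise. On vectors constant on classes its eigenvalues are $3,1,1,1$, up to $O(1/n)$. So its determinant is $3/e+O(1/n)$. Since $\sum_fr_f^2=O(1/n)$, Theorem \ref{tool}(a) gives
$$\Phi(p)=(1+O(1/n))\,4\sqrt{3\pi n}\,e^{-2n}.$$
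Every pairing has the same weight $n^{-n}e^{\phi(V)}$, and the formula follows.

\medskip
(c) The probability equals $p_{f_1}\cdots p_{f_k}Z_p(V\setminus\bigcup_if_i)/Z_p(V)$, so Theorem \ref{tool}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Regard $\phi$ as a function of $i/n$ and of $d/n$. By Theorem \ref{finite}(a) and the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence converging uniformly to Lipschitz functions $a$ on $[0,2]$ and $b$ on $[0,1]$, with $a(0)=0$. The limit of \eqref{scale} is
\begin{equation}\label{limit}
e^{-a(x)}=\int_0^2 1_{|x-y|\le1}\,e^{a(y)+b(|x-y|)}dy,\qquad e^{-b(s)}=\int_0^{2-s}e^{a(x)+a(x+s)}dx .
\end{equation}
Thus the function $g$ of the statement lies in $\cM$. Every $g'\in\cM$ is a probability density with $\int g'\log g=\int a+\int b$, and so
$$\int g'\log g'-\int g\log g=\int g'\log(g'/g)\ge0,$$
with equality only for $g'=g$. Hence $g$ is the unique minimizer, and $H=\int a+\int b$. The function $g$ determines $a$ and $b$, because $g(x,x)=e^{2a(x)+b(0)}$ and $a(0)=0$. So the whole sequence $\phi$ converges.

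\medskip
(b) Put $\phi^*_i:=a((i-\frac12)/n)$ and $\phi^*_d:=b(\min(d/n,1))$. By \eqref{limit} all partial derivatives of $\Lambda$ at $\phi^*$ are $O(1/n)$. Convexity gives
$$0\le\Lambda(\phi^*)-\Lambda(\phi)\le\nabla\Lambda(\phi^*)\cdot(\phi^*-\phi)=o(1).$$

The right sides of \eqref{limit} are convolutions of two compactly supported functions of bounded variation, so their second derivatives are finite measures. Hence $a'$ and $b'$ have bounded variation, and the midpoint and trapezoid rules below have error $O(n^{-2})$. For $d\le n$, the sum $n^{-1}\sum_{f\ni d}e^{\phi^*(f)}$ is the midpoint rule for $\int g(x,x+d/n)dx=1$. For the $h$ remaining differences it is $1+O(1/n)$. So $\Lambda(\phi^*)=n-\phi^*(V)+o(1)$, while $\Lambda(\phi)=n-\phi(V)$. It follows that
$$\phi(V)=\phi^*(V)+o(1)=nH+(h+\tfrac12)(b(1)-b(0))+o(1).$$

Next, $\sum_fp_f^2\to\int_\Omega g^2$. Since $\tr(K+\Pi)=1$, one has $\det(\Gamma+\Pi)=e\det_2(I+K+\Pi)$. The step kernels $n(K+\Pi)$ converge boundedly and almost everywhere to the kernel of $\mathcal K_g+\mathcal P$, and $\det_2$ is continuous in the Hilbert--Schmidt norm \cite[Theorem 9.2]{Simon}. So the determinant tends to $e\det_2(I+\mathcal K_g+\mathcal P)$, which is positive by Lemma \ref{gap}(c). Substituting these limits in Theorem \ref{finite}(b) and applying Stirling's formula proves (b).

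\medskip
(c) The function \eqref{G0} has $\int_\Omega G_0\log G_0=3\int_0^1s^2\log s\,ds=-1/3$. It is continuous and vanishes at $(1,1)$, so it differs from $g$, and $H<-1/3$. Jensen's inequality on each line $y=x+s$ gives $H\ge-\int_0^1\log(2-s)ds=1-2\log2$. Equality would force $g(x,x+s)=1/(2-s)$, and then the first marginal at $x=0$ would be $\log2$ instead of $1$.

\medskip
(d) Let $\psi$ be bounded and continuous, and let $X$ be the sum of $\psi(i/n,j/n)$ over the pairs. By Theorem \ref{finite}(c), $\E X/n\to\int\psi g$. The sum of $p_fp_{f'}$ over intersecting $f,f'$ is $O(n)$, so the same theorem gives $\operatorname{Var}X=O(n)$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sts}]
Take $V=\{1,\dots,3n\}$ as a single class, so that all triples are allowed and $\Pi=0$. Let $p_f:=1/(3n-2)$ on the difference triples of Section \ref{sec:eg}, and let $r_f:=1/\binom{3n-1}2$ on all triples. Both are stochastic, and $r$ is regular.

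For $u\ne v$, the only pair $L$ which can form a difference triple with both is $\{(u+v)/2,(u-v)/2\}$, computed in $\Z_q$ up to sign. It does so except for a bounded number of $v$ for each $u$. Each triple occurs boundedly often in the resulting identities $\phi_u-\phi_v=\phi(L\cup\{u\})-\phi(L\cup\{v\})$, so $p$ is rigid by Remark \ref{check}(i).

The third vertex of a difference triple through $u,v$ is $u+v$ or $u-v$, up to sign. Hence $K_{uv}\le2/(3n-2)$, with equality outside a bounded number of entries in each row. This gives (R1) and (R2). Apart from the same entries, $(3n-2)M(\xi)$ is a sum of two Toeplitz and two Hankel matrices built from $\xi$, which gives (R3).

The difference of the matrices $\Gamma$ of $p$ and $r$ has zero diagonal, and the absolute values of its entries add up to $O(1)$. Differentiating $\log\det\Gamma$ along the segment from $r$ to $p$ and using Lemma \ref{gap}(c) shows that the two determinants have ratio $1+O(1/n)$. Also $\sum_fp_f^2=\frac13+O(1/n)$, $\sum_fr_f^2=O(1/n)$, and
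$$Z_r(V)=\frac{(3n)!}{6^nn!}\binom{3n-1}2^{-n}=(1+O(1/n))\sqrt3\,e^{1-2n}.$$
By Theorem \ref{tool}, $Z_p(V)=(1+O(1/n))\sqrt3\,e^{5/6-2n}$. The number of systems is $2^n(3n-2)^nZ_p(V)=(q-5)^nZ_p(V)$, and $(q-5)^n=(1+O(1/n))e^{-5/6}q^n$.
\end{proof}

\section{Appendix: Proof of Theorem \ref{tool}}\label{app2}

Fix regular weights $w$ and write $Z=Z_w$. All estimates depend only on the bounds in the definition of regularity, so they are uniform along the segment from $r$ to $p$.

\begin{defn}
Let $Y$ be a real function on subsets of $V$. For disjoint allowed triples $f_1,\dots,f_k$, write $f_J:=\bigcup_{i\in J}f_i$ and
$$\Delta(f_1,\dots,f_k):=\sum_{J\subset[k]}(-1)^{k-|J|}Y(f_J).$$
Let $a_k(Y)$ be the maximum of $|\Delta(f_1,\dots,f_k)|$, with $a_0(Y)=|Y(\emptyset)|$ and $a_k(Y)=0$ for $k<0$. For $Y(S)=Z(V\setminus S)$ write simply $a_k$.
\end{defn}

The first four lemmas bound $a_k$ for $k$ proportional to $n$. The fifth relates different values of $k$.

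\begin{lem}\label{entropy}
If $|S|\le cn$, then $\log Z(V\setminus S)\le-2n+C|S|^2/n+C\sqrt n$.
\end{lem}

\begin{proof}
Let $W:=V\setminus S$, and assume $Z(W)>0$. For $v\in W$ put $d_v:=\sum_{v\in f\subset W}w_f$, so that $d_v\ge1/2$ by (R1). Choose a partition $\sigma$ of $W$ with probability proportional to its weight. Then $\log Z(W)$ is the entropy of $\sigma$ plus $\E\sum_{f\in\sigma}\log w_f$.

Give the vertices independent uniform labels $t_v\in[0,1]$, and reveal their triples in decreasing order of label. Call $v$ \emph{new} if it is uncovered at its turn. Let $N_v$ be the total weight of the triples $f\ni v$ in $W$ which are uncovered at that moment. The chain rule and the inequality $\sum_fq_f\log(w_f/q_f)\le\log\sum_fw_f$ for probability vectors $q$ give
$$\log Z(W)\le\sum_{v\in W}\E\big[1_{v\text{ new}}\log N_v\big].$$

Given $\sigma$, let $\beta_v$ be the total weight of the triples $f\ni v$ which have two vertices in one part of $\sigma$. By (R1), $\sum_v\beta_v\le C$. Given also $t_v=t$, the vertex $v$ is new with probability $t^2$. Conditionally on this, every triple $f\ni v$ in $W$ not counted in $\beta_v$ is uncovered with probability $t^6$. By Jensen's inequality the contribution of $v$, given $\sigma$, is at most
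$$\int_0^1t^2\log(d_vt^6+\beta_v)\,dt\le\tfrac13\big(\log d_v-2+\pi\sqrt{\beta_v/d_v}\big).$$
Using $\log d_v\le d_v-1$ gives $\log Z(W)\le\sum_{f\subset W}w_f-|W|+C\sqrt n$. Finally, Bonferroni's inequality and (R1) give $\sum_{f\subset W}w_f\le n-|S|+C|S|^2/n$.
\end{proof}

\begin{defn}
Write $z^S:=\prod_{v\in S}z_v$, and let $[z^S]F$ be the coefficient of this monomial in $F$. Put
$$P(z):=\sum_fw_fz^f,\qquad Q:=P/n,\qquad \Psi_f:=\prod_{v\in f}\partial_vP,\qquad \|F\|:=\sum_{S\subset V}\big|[z^S]F\big| .$$
Thus $Z(W)=[z^W]e^P$. Let $\cZ$ be the set of $z\in\C^V$ with $\|z\|_\infty\le n^{0.01}$ which can be written as $z=y+\xi$, where
$$\sum_{v\in B}|y_v|^2\le|B|\ \text{ for every block }B,\qquad\|M(\xi)\|_{\op}\le C_*n^{-0.09}.$$
Here $C_*$ is a sufficiently large constant.
\end{defn}

\begin{lem}\label{smooth}
Uniformly over polynomials $F$, one has $\|F\|\le e^{o(n)}\sup_{z\in\cZ}|F(z)|$.
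\end{lem}

\begin{proof}
For a vector $\mathbf j=(j_B)$, let $F_{\mathbf j}$ be the part of $F$ which has degree $j_B$ in the variables of each block $B$. Only the $e^{o(n)}$ vectors with $j_B\le|B|$ for all $B$ contribute to $\|F\|$. Let the $z_v$ be independent and uniform on the unit circle. Monomials are orthonormal, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\|F_{\mathbf j}\|^2\le\E|F_{\mathbf j}(z)|^2\prod_B\frac{|B|^{j_B}}{j_B!}.
\end{equation}

On each block expand $z_v=\sum_{l=1}^{|B|}c_le^{2\pi\mathrm ilv/|B|}$, so that $\sum_l|c_l|^2=1$. Let $y$ collect the terms with $|c_l|>n^{-1/4}$, of which there are at most $\sqrt n$ in each block, and let $\xi:=z-y$. Then $\|\xi\|_2^2\le3n$, and summing geometric series gives
$$\sup_\omega\Big|\sum_{v\in B}\xi_ve^{\mathrm i\omega v}\Big|\le Cn^{-1/4}|B|\log n .$$
Let $s_B>0$ be given by $s_B^2:=\max\{n^{-0.02},|B|^{-1}\sum_{v\in B}|y_v|^2\}$. By (R3), the vector equal to $\zeta_Bz_v/s_B$ on each block lies in $\cZ$ for all phases $\zeta_B$. Extracting $F_{\mathbf j}$ by averaging over these phases gives
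$$|F_{\mathbf j}(z)|\le\sup_{\cZ}|F|\prod_Bs_B^{j_B}.$$

The $s_B$ are independent, and it remains to bound their moments. For $\alpha\in\C^B$, the multinomial theorem gives $\E|\sum_{v\in B}\alpha_vz_v|^{2j}\le j!\,\|\alpha\|_2^{2j}$. Let $z'$ be the projection of $z|_B$ on a fixed subspace of dimension $D$, and let $G$ be a standard complex Gaussian vector in that subspace. Since $j!\,\|z'\|_2^{2j}=\E_G|\langle z,G\rangle|^{2j}$, it follows that
$$\E\|z'\|_2^{2j}\le\E\|G\|_2^{2j}=D(D+1)\cdots(D+j-1)\le j!\,(j+1)^D .$$
Summing over all sets of at most $\sqrt n$ frequencies gives, for $j\le|B|$,
$$\frac{|B|^j}{j!}\,\E s_B^{2j}\le e^{|B|n^{-0.02}}+e^{C\sqrt n\log n}.$$
The product of these bounds over the $O(n^{0.1})$ blocks is $e^{o(n)}$. With \eqref{cs} this proves the lemma.
\end{proof}

\begin{lem}\label{peak}
Fix a small $\gamma>0$, and let $n$ be large. Every $z\in\cZ$ has $|Q(z)|\le1+o(1)$. Moreover there is a set of $O(n^{0.92})$ exceptional vertices such that every allowed triple $f$ avoiding them satisfies
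\begin{enumerate}[(a)]
\item $|\Psi_f(z)|\le C$,
\item $|\Psi_f(z)-Q(z)^2|\le C\gamma^{1/8}$, provided $|Q(z)|\ge1-\gamma$.
\end{enumerate}
The constant $C$ does not depend on $\gamma$.
\end{lem}

\begin{proof}
Write $z=y+\xi$. The form $z_1^{\mathsf T}M(z_2)z_3$ is symmetric and trilinear, and $P(z)=\frac16z^{\mathsf T}M(z)z$. Therefore $P(z)-P(y)=O(n^{0.93})$, and
$$\|\nabla P(z)-\nabla P(y)\|_2=\tfrac12\|M(\xi)(z+y)\|_2=O(n^{0.42}).$$
Call $v$ exceptional if $|\partial_vP(z)-\partial_vP(y)|>n^{-0.04}$. There are $O(n^{0.92})$ such vertices, and it suffices to prove all assertions for $y$, with no exceptions.

The matrix of the quadratic form $\partial_vP$ has row sums $O(1/n)$ by (R1). So for all $v$ and all vectors $y',y''$,
\begin{equation}\label{lip}
|\partial_vP(y')-\partial_vP(y'')|\le\frac Cn\|y'-y''\|_2\big(\|y'\|_2+\|y''\|_2\big).
\end{equation}
This proves (a). Next put
$$S_1:=\sum_fw_f\sum_{v\in f}|y_v|^2=\|y\|_2^2,\qquad S_2:=\sum_fw_f\sum_{v\in f}|y^{f\setminus v}|^2=\frac12\sum_{u,v}K_{uv}|y_u|^2|y_v|^2 .$$
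Then $S_1\le3n$, and $S_2\le3n+o(n)$ by (R2). Since $3|P(y)|\le\sqrt{S_1S_2}$, one has $|Q(y)|\le1+o(1)$.

For (b), both $\Psi_f$ and $Q^2$ are homogeneous of degree $6$. After multiplying $y$ by a phase, one may assume that $Q(y)$ is real and at least $1-2\gamma$. Then $S_1\ge3n-C\gamma n$, and
\begin{equation}\label{defect}
\sum_fw_f\sum_{v\in f}\big(|y_v|-|y^{f\setminus v}|\big)^2\le S_1+S_2-6P(y)\le C\gamma n .
\end{equation}

Suppose each of $s_1,s_2,s_3\ge0$ is within $t$ of the product of the other two. Then $s_1$ is within $4t$ of $\{0,1\}$. Indeed, if $s_2+s_3\ge\frac12$ this follows from $(s_2+s_3)|1-s_1|\le2t$, and otherwise $s_1\le s_2/2+t\le s_1/4+3t/2$. So by \eqref{defect} the vector $(|y_v|)$ is within Euclidean distance $C\sqrt{\gamma n}$ of a $0$--$1$ vector. By the lower bound on $S_1$, that vector has at most $C\gamma^{1/2}n$ zeros. Hence there is a vector $y'$ with entries of modulus one and $\|y-y'\|_2\le C\gamma^{1/4}\sqrt n$.

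Now \eqref{lip} and Euler's identity $3P=\sum_vz_v\partial_vP$ give $Q(y')=1+O(\gamma^{1/4})$. Thus
$$\sum_fw_f|y'^f-1|^2=2n-2\operatorname{Re}P(y')\le C\gamma^{1/4}n .$$
Apply Lemma \ref{gap}(a) to the argument of $y'$. It yields a vector $\chi$ with entries of modulus one such that $\|y-\chi\|_2\le C\gamma^{1/8}\sqrt n$, and $\chi^f=1+O(\gamma^{1/8})$ for all allowed $f$. By \eqref{lip}, for every $v$,
$$\partial_vP(y)=\partial_vP(\chi)+O(\gamma^{1/8})=\chi_v^{-1}+O(\gamma^{1/8}).$$
Multiplying over $v\in f$ gives $\Psi_f(y)=1+O(\gamma^{1/8})$, which proves (b).
\end{proof}

\begin{lem}\label{high}
For every $\delta>0$ there are arbitrarily small $\kappa>0$ such that $a_k\le\delta^ke^{-2n}$ for $k=\lfloor\kappa n\rfloor$ and all large $n$.
\end{lem}

\begin{proof}
Choose $\gamma$ small, then $\epsilon$ small in terms of $\gamma$, and set $\kappa:=\epsilon^2$. In this proof $C$ does not depend on $\gamma$ or $\epsilon$. Factors $e^{o(n)}$ and $e^{C\epsilon^2n}$ can therefore be absorbed in $C^k$. Fix disjoint allowed triples $f_1,\dots,f_k$ with union $A$. Assume for the moment that
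\begin{equation}\label{claim}
\Big|[z^U]\,e^P\prod_{i\in J}(1-\Psi_{f_i})\Big|\le C^k\gamma^{|J|/8}e^{-2n}
\end{equation}
for all $J\subset[k]$ and all $U\subset V$ with $|U|\ge3n-9k$.

Since $Z((V\setminus A)\cup f_J)=[z^{V\setminus A}]\,\partial_{f_J}e^P$, where $\partial_S:=\prod_{v\in S}\partial_v$, one has
$$\Delta(f_1,\dots,f_k)=[z^{V\setminus A}]\sum_{J\subset[k]}(-1)^{|J|}\partial_{f_J}e^P .$$
The derivative $\partial_{f_J}e^P$ is $e^P$ times the sum of $\prod_T\partial_TP$ over the partitions of $f_J$ into parts $T$ of size at most three. Group the terms by the family $\cC$ of parts of size two or three. Let $J(\cC)$ be the set of $i$ for which $f_i$ meets a member of $\cC$. Summing over $J\supset J(\cC)$ gives
$$\Delta(f_1,\dots,f_k)=\sum_{\cC}(-1)^{|J(\cC)|}[z^{V\setminus A}]\,G_{\cC}\,e^P\prod_{i\notin J(\cC)}(1-\Psi_{f_i}).$$
Here $G_{\cC}$ is the product of $\partial_TP$ over $T\in\cC$ and of $\partial_vP$ over the remaining $v\in f_{J(\cC)}$. It has degree at most $6k$, and its coefficients are nonnegative with sum $m_{\cC}:=\prod_{T\in\cC}\partial_TP(\mathbf 1)$.

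By (R1), the numbers $\partial_TP(\mathbf 1)$ for pairs and triples $T\subset A$ add up to at most $Ck^2/n$. So the sum of $m_{\cC}$ over families with $l$ members is at most $(C\kappa k)^l/l!$. The families with $l\ge k/6$ have total at most $C^k\kappa^{k/6}$. The other families have total at most $C^k$, and satisfy $|J(\cC)|\le k/2$. Applying \eqref{claim} for each monomial of $G_{\cC}$ gives
$$a_k\le C^k\big(\kappa^{k/6}+\gamma^{k/16}\big)e^{-2n},$$
which is at most $\delta^ke^{-2n}$ for small $\gamma$ and $\epsilon$.

To prove \eqref{claim}, one may suppose $|U|=3N$, since otherwise the coefficient vanishes. Let $j:=|J|$, $m:=\lfloor\epsilon n\rfloor$, and
$$F_\zeta:=Q^m\prod_{i\in J}(Q^2-\zeta^2\Psi_{f_i}).$$
A product of $l$ of the $\Psi_{f_i}$ has degree $6l$, so it is paired only with the term $n^{N-2l}Q^{N-2l}/(N-2l)!$ of $e^P$. For $\zeta$ uniform on the unit circle, $n^{N-2l}/(N-2l)!=\E\,e^{n\zeta}\zeta^{2l-N}$. Hence the coefficient in \eqref{claim} equals
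$$\E\Big[e^{n\zeta}\zeta^{-N}\,[z^U]\,F_\zeta\,Q^{n-\nu}\Big],\qquad \nu:=n-N+m+2j\le2\epsilon n .$$
By Lemma \ref{entropy} and Stirling's formula, for $|W|=3(n-\nu)$,
$$[z^W]Q^{n-\nu}=\frac{(n-\nu)!}{n^{n-\nu}}\,Z(W)\le e^{-3n+C\nu^2/n+o(n)}\le C^ke^{-3n}.$$
As $|e^{n\zeta}|=e^{n-n|\zeta-1|^2/2}$, Lemma \ref{smooth} bounds the left side of \eqref{claim} by
$$C^ke^{-2n}\sup_{|\zeta|=1,\ z\in\cZ}e^{-n|\zeta-1|^2/2}|F_\zeta(z)| .$$

Now apply Lemma \ref{peak}. The $f_i$ are disjoint, so only $O(n^{0.92})$ of them contain an exceptional vertex. Their factors in $F_\zeta(z)$ are each $O(n^{0.06})$, and contribute $e^{o(n)}$ in total. Every other factor is at most $C$, and $|Q(z)|^m\le e^{o(n)}$.

If $|Q(z)|<1-\gamma$ or $|\zeta-1|>\gamma$, the expression under the supremum is at most $C^k\max\{e^{-\gamma m},e^{-\gamma^2n/2}\}$. This is at most $C^k\gamma^{k/8}$ when $\epsilon$ is small. In the remaining case, every factor without an exceptional vertex is at most $C\gamma^{1/8}$, and the expression is at most $C^k\gamma^{j/8}$. This proves \eqref{claim}.
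\end{proof}

The function $Y(S)=Z(V\setminus S)$ satisfies the hypothesis of the next lemma with $\eta=0$, as one sees by specifying the triple which covers $v$.

\begin{lem}\label{rec}
Let $1\le k\le cn$. Suppose that
\begin{equation}\label{ks}
\Big|\sum_{f\ni v,\ f\cap S=\emptyset}w_fY(S\cup f)-Y(S)\Big|\le\eta
\end{equation}
whenever $S$ is a union of fewer than $k$ disjoint allowed triples and $v\notin S$. Then, for a constant $C_1\ge1$,
$$a_k(Y)\le C_1\Big(a_{k+1}(Y)+\frac kn\sum_{j=1}^3a_{k-j}(Y)+2^k\eta\Big).$$
\end{lem}

\begin{proof}
Let $\tau$ be the expression in the large brackets. Fix disjoint allowed triples $f_1,\dots,f_{k-1}$ with union $A$. For allowed $f$ outside $A$, put $D(f):=\Delta(f_1,\dots,f_{k-1},f)$. The aim is to show that $D=O(\tau)$.

First take the alternating sum of \eqref{ks} over $S=f_J$, for a vertex $v\notin A$. A triple $f\ni v$ outside $A$ contributes $w_f[D(f)+\Delta(f_1,\dots,f_{k-1})]$. A triple $f\ni v$ which meets $j\in\{1,2\}$ of the $f_i$ contributes at most $w_f[a_{k-j}(Y)+a_{k-j-1}(Y)]$ in absolute value. The triples of the second kind have total weight $O(k/n)$, and so
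\begin{equation}\label{mean}
\sum_{f\ni v,\ f\cap A=\emptyset}w_fD(f)=O(\tau)\qquad(v\notin A).
\end{equation}

Next, for disjoint allowed $f,f'$ outside $A$, the quantity
$$\Delta(f_1,\dots,f_{k-1},f,f')+D(f)+D(f')+\Delta(f_1,\dots,f_{k-1})$$
is the alternating sum of $Y(f_J\cup f\cup f')$, and so depends only on $f\cup f'$. Exchanging two vertices of the same class between $f$ and $f'$ therefore changes $D(f)+D(f')$ by at most $2\tau$.

It follows that for $u\sim v$ outside $A$, the difference $D(L\cup\{u\})-D(L\cup\{v\})$ is independent of the pair $L$ up to $4\tau$. To see this, compare two pairs with a third pair disjoint from both. Fix a base vertex outside $A$ in each class, and let $\phi_u$ be a value of this difference when $v$ is the base vertex. Using a pair $L$ which avoids $u$, $v$ and the base vertex shows that the difference is $\phi_u-\phi_v+O(\tau)$ for all $u\sim v$ outside $A$.

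Two triples of one type are joined by at most three replacements of a vertex within its class. So $D(f)-\phi(f)$ is constant on each type, up to $O(\tau)$. The types are linearly independent, so these constants can be removed by adding to $\phi$ a function which is constant on classes. Thus
\begin{equation}\label{add}
D(f)=\phi(f)+O(\tau)\qquad\text{for all allowed $f$ outside }A .
\end{equation}

Let $\mu$ be the maximum of $|\phi(f)|$ over these triples. Then $\phi$ varies by at most $2\mu$ on each class. Extend $\phi$ to $A$ by copying the values at the base vertices, so that $|\phi(f)|\le7\mu$ for every allowed $f$. By \eqref{mean} and \eqref{add}, the entry $(\Gamma\phi)_v=\sum_{f\ni v}w_f\phi(f)$ is $O(\tau+\mu k/n)$ for $v\notin A$, and it is $O(\mu)$ for $v\in A$.

Since $\phi-\Pi\phi=(I-R)\Gamma\phi$, Lemma \ref{gap}(c) shows that $\phi-\Pi\phi=O(\tau+\mu k/n)$ outside $A$. The function $\Pi\phi$ sums to zero on allowed triples, so $\mu\le C(\tau+\mu k/n)$. For $k\le cn$ this gives $\mu=O(\tau)$, and \eqref{add} completes the proof.
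\end{proof}

\begin{proof}[Proof of Theorem \ref{tool}]
Let $w=tp+(1-t)r$ and $Z^+:=Z(V)+e^{-2n}$. The first step is to show that
\begin{equation}\label{low}
a_k=O(n^{-k/3})Z^+\qquad\text{for every fixed }k .
\end{equation}
Apply Lemma \ref{high} with $\delta=1/(8C_1)$ and a small $\kappa$, and put $k_*:=\lfloor\kappa n\rfloor$. By Lemma \ref{rec},
\begin{equation}\label{rec2}
a_k\le C_1a_{k+1}+C_1\frac kn(a_{k-1}+a_{k-2}+a_{k-3})\qquad(1\le k<k_*).
\end{equation}
Consider the sequences $\lambda_k:=(k!\,(36C_1/n)^k)^{1/3}$ and $\mu_k:=(4C_1)^{-k}$ for $k\ge0$. If $\kappa$ is small, substituting either one in the right side of \eqref{rec2} gives at most half of its $k$th term. For $\mu_k$ this is immediate. For $\lambda_k$ it follows from
$$\frac{\lambda_{k+1}}{\lambda_k}\le(36C_1\kappa)^{1/3},\qquad\frac{\lambda_k}{\lambda_{k-j}}\ge\frac{12C_1k}{n}\quad(1\le j\le\min(3,k)).$$
The sequence $b_k:=\lambda_ka_0+\mu_k2^{-k_*}e^{-2n}$ has the same property, and it dominates $a_k$ at $k=0$ and $k=k_*$. If the maximum of $a_k/b_k$ exceeded $1$, it would be attained strictly between these indices, where \eqref{rec2} bounds it by half of itself. So $a_k\le b_k$, which proves \eqref{low}. Applying \eqref{rec2} for $k=2$ and $k=1$ then gives
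\begin{equation}\label{low2}
a_k=O(1/n)Z^+\qquad\text{for every fixed }k\ge1 .
\end{equation}

The second step is to identify the term of order $1/n$. Define
$$F(S):=\alpha(S)+\sum_{\{u,v\}\subset S}R_{uv}-\sum_{f\subset S}w_f,$$
where the first sum is over pairs of distinct vertices, and $\alpha\in\R^V$ is chosen so that $\sum_{f\ni v}w_fF(f)=0$ for all $v$. This condition has the form $\Gamma\alpha=\beta$, where $\beta$ has entries $O(1/n)$ and is a linear combination of the vectors $1_f$ with $f$ allowed. So $\beta\perp\cN$, and $\alpha=(I-R)\beta$ is a solution with entries $O(1/n)$.

The function $1+F$ satisfies \eqref{ks} with $\eta=O(n^{-2})$ when $S$ is a union of a bounded number of disjoint allowed triples. To check this, fix $v\notin S$, and let $\omega$ be the total weight of the triples formed by $v$ and two vertices of $S$. The triples $f\ni v$ which meet $S$ have total weight $(K1_S)_v-\omega=O(1/n)$. Since $F(S)=O(1/n)$, the expression in \eqref{ks} equals
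\begin{equation}\label{verify}
\sum_{f\ni v,\ f\cap S=\emptyset}w_f[F(S\cup f)-F(S)]-(K1_S)_v+\omega+O(n^{-2}).
\end{equation}
Here
$$F(S\cup f)-F(S)=F(f)+1_f^{\mathsf T}R1_S-\sum_{f'}w_{f'},$$
where $f'$ runs over the triples in $S\cup f$ which meet both $S$ and $f$.

For the first two terms, the restriction $f\cap S=\emptyset$ can be dropped at a cost of $O(n^{-2})$. The first then contributes $0$. The second contributes $(\Gamma R1_S)_v=(K1_S)_v$, because $\Gamma R=K+\Pi$ and $\Pi1_S=0$. In the third term, the triples with $f'\cap f=\{v\}$ contribute $-\omega+O(n^{-2})$. Those with exactly one vertex in $f\setminus v$ contribute at most $(C/n)\sum_{u,u'\in S\cup\{v\}}K_{uu'}=O(n^{-2})$. Those which contain $f\setminus v$ contribute $O(n^{-2})$ by the second part of (R1). So \eqref{verify} is $O(n^{-2})$.

Now apply Lemma \ref{rec} to $Y(S):=Z(V\setminus S)-Z(V)(1+F(S))$. One has $a_0(Y)=0$. Each term of $F$ involves at most three vertices, so $a_6(Y)=a_6$, which is $O(n^{-2})Z^+$ by \eqref{low}. For $1\le k\le5$ the lemma gives
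$$a_k(Y)\le C_1a_{k+1}(Y)+\frac Cn\max_{j\le5}a_j(Y)+O(n^{-2})Z^+ .$$
Descending from $k=5$ to $k=1$ shows that $\max_{j\le5}a_j(Y)=O(n^{-2})Z^+$. In particular, uniformly over allowed $f$,
\begin{equation}\label{ratio}
Z(V\setminus f)=Z(V)(1+F(f))+O(n^{-2})Z^+ .
\end{equation}

The last step is to differentiate in $t$, which is denoted by a dot. One has $\dot Z(V)=\sum_f\dot w_fZ(V\setminus f)$, where $\dot w=p-r$ satisfies $\sum_f|\dot w_f|\le2n$. Also $\sum_{f\ni v}\dot w_f=0$ for all $v$, so the constant term and the term $\alpha(f)$ of $1+F(f)$ cancel in this sum. Using $\tr\dot\Gamma=0$ one gets
$$\sum_f\dot w_f(1+F(f))=\frac12\tr(\dot\Gamma R)-\sum_f\dot w_fw_f=-\frac12\,\frac d{dt}\Big[\log\det(\Gamma+\Pi)+\sum_fw_f^2\Big].$$
The expression in square brackets is $O(1)$, by Lemma \ref{gap}(c) and (R1). Together with \eqref{ratio}, this gives
$$\Big|\frac d{dt}\Phi(w)\Big|\le\frac Cn\big(\Phi(w)+e^{-2n}\big).$$
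Since $\Phi(r)\ge ce^{-2n}$, Gronwall's inequality proves (a). In particular $Z^+=O(Z(V))$ at $t=1$. Part (b) follows from \eqref{low2}, because $Z(V\setminus f_{[k]})$ is the sum of $\Delta(f_i:i\in J)$ over all $J\subset[k]$.
\end{proof}

\end{document}
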